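\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}
\usepackage[text={6in,9in},centering]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cdim}{Confdim}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\arccosh}{arccosh}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbf H}
\def\h{\mathcal H}

\title[Coarse Embeddings at the Critical Conformal Dimension]{From Coarse Embedding to Quasi-isometry at the Critical Conformal Dimension}
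\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X,Y$ be cocompact Gromov hyperbolic spaces, for instance hyperbolic groups, whose boundaries have the same conformal dimension, and suppose that $\partial Y$ attains this dimension. We prove that (1) the image of every regular map $X\to Y$ coarsely contains arbitrarily large balls; (2) if $X$ coarsely embeds into $Y$, then $X$ and $Y$ are quasi-isometric; (3) a regular map forces a quasi-isometry when $X,Y$ are rank one symmetric spaces, but not in general. In particular, the complex hyperbolic plane does not coarsely embed into real hyperbolic $5$-space, and there is no coarse embedding between distinct Bourdon buildings of equal conformal dimension. The latter answers a question of Pallier.
\end{abstract}
\maketitle

\section{Introduction}

Deciding whether one space can be placed inside another at large scales is a basic problem of geometric group theory. A map $f:X\to Y$ between metric spaces is \emph{coarsely Lipschitz} if $d(f(x),f(x'))\leq Ld(x,x')+L$ for some constant $L$. Such a map is a \emph{coarse embedding} if for every $R$ there is an $N$ such that the preimage of each ball of radius $R$ has diameter at most $N$. It is \emph{regular} if each such preimage can merely be covered by $N$ balls of radius $N$. For graphs of bounded degree, this is the notion studied by Benjamini, Schramm and Tim\'ar~\cite{BST12}. The inclusion of a finitely generated subgroup in a finitely generated group is always a coarse embedding, however distorted the subgroup may be.

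By a \emph{cocompact hyperbolic space} we mean a proper geodesic Gromov hyperbolic space $X$ whose isometry group acts cocompactly and whose boundary $\partial X$ has at least three points. Examples include Cayley graphs of non-elementary hyperbolic groups and negatively curved homogeneous manifolds. The \emph{conformal gauge} of $\partial X$ consists of the metrics that are quasisymmetrically equivalent to a visual metric. The (Ahlfors regular) \emph{conformal dimension}, which goes back to Pansu~\cite{Pan89a}, is
\[
 \cdim\partial X:=\inf\{Q:\text{ the conformal gauge of $\partial X$ contains an Ahlfors $Q$-regular metric}\}.
\]
We say that it is \emph{attained} if the infimum is a minimum. It is attained for the rank one symmetric spaces $\HH^n_{\mathbb K}$, $n\geq2$, and for the Bourdon buildings $I_{p,q}$, $p\geq5$, $q\geq3$, whose chambers are regular right-angled $p$-gons with $q$ chambers along each edge. The values are
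\[
 \cdim\partial\HH^n_{\mathbb K}=(n+1)\dim_\R\mathbb K-2,\qquad
 \cdim\partial I_{p,q}=1+\frac{\log(q-1)}{\arccosh\frac{p-2}{2}};
\]
see~\cite{Pan89a,Bou97,BP99}, and~\cite{MT10} for general background.

A quasi-isometric embedding induces a quasisymmetric embedding of the boundaries, and so it cannot lower the conformal dimension. Coarse embeddings are harder to handle, because they need not extend continuously to the boundary even for subgroups, as Baker and Riley showed~\cite{BR13}. Pansu~\cite{Pan21} nevertheless proved that the critical exponent for the $\ell^p$-cohomology of the domain is at most the conformal dimension of the target. Hume, Mackay and Tessera~\cite{HMT20,HMT22} treated regular maps by means of Poincar\'e profiles and related estimates.

\begin{theorem}[{\cite[Theorem 1.13]{HMT22}}]\label{thm:hmt}
Let $G,H$ be non-elementary hyperbolic groups. Suppose that $\cdim\partial G>1$ is attained by a metric admitting a $1$-Poincar\'e inequality. If there is a regular map $G\to H$, then $\cdim\partial G\leq\cdim\partial H$.
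\end{theorem}

Further classes of domains were treated by Hume and Mackay~\cite{HM25}. These inequalities give no information when the two dimensions agree, which already happens for the examples above. Both $\HH^2_\C$ and $\HH^5_\R$ have conformal dimension $4$, and $I_{5,3}$ has the same conformal dimension as $I_{9,5}$. In each pair, the two spaces even have the same $L^p$-Poincar\'e profiles for all $p$~\cite{HMT22}.

\begin{question}\label{que:1}
Let $X,Y$ be cocompact hyperbolic spaces with $\cdim\partial X=\cdim\partial Y$.
\begin{enumerate}
 \item If $X,Y$ are non-isomorphic Bourdon buildings, can $X$ coarsely embed into $Y$?
 \item If $X,Y$ are non-homothetic rank one symmetric spaces, can there be a coarse embedding, or at least a regular map, from $X$ to $Y$?
\end{enumerate}
\end{question}

The first question is due to Pallier~\cite{Pal21}. The second is the case left undecided by~\cite[Corollary 1.14]{HMT22}. We answer both in the negative. The main step is the following theorem, in which $\partial X$ is not required to attain its conformal dimension, to support a Poincar\'e inequality, or even to be connected. Call a subset of $Y$ \emph{large} if, for some $R$, its $R$-neighborhood contains balls of every radius.

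\begin{theorem}\label{thm:main1}
Let $X,Y$ be cocompact hyperbolic spaces and let $f:X\to Y$ be a regular map. Suppose that the conformal gauge of $\partial Y$ contains an Ahlfors $Q$-regular metric. Then $\cdim\partial X\leq Q$, and if equality holds then $f(X)$ is large.
\end{theorem}

The inequality, a form of which was anticipated in~\cite{Pan21}, comes out of the proof along the way. Our concern is the case of equality, which leads to the following rigidity theorem.

\begin{theorem}\label{thm:main2}
Let $X,Y$ be cocompact hyperbolic spaces with $\cdim\partial X=\cdim\partial Y$, and suppose that $\cdim\partial Y$ is attained.
\begin{enumerate}
 \item If $X$ coarsely embeds into $Y$, then $X$ and $Y$ are quasi-isometric.
 \item If $X,Y$ are rank one symmetric spaces and there is a regular map $X\to Y$, then $X$ and $Y$ are homothetic.
 \item In general, a regular map $X\to Y$ may exist although $X$ and $Y$ are not quasi-isometric.
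\end{enumerate}
\end{theorem}

Attainment cannot be dropped from (1); see Remark~\ref{rem:attain}. By (3), no invariant that is monotone under all regular maps can account for (1). This applies to the asymptotic dimension and to the Poincar\'e profiles. Part (2) settles Question~\ref{que:1}(2), and the first item below settles Question~\ref{que:1}(1).

\begin{corollary}\label{cor:main}
Let $G$ be a non-elementary hyperbolic group.
\begin{enumerate}
 \item If $I_{p,q}$ coarsely embeds into $I_{p',q'}$ and $(p,q)\neq(p',q')$, then $\cdim\partial I_{p,q}<\cdim\partial I_{p',q'}$.
 \item If $G$ coarsely embeds into a rank one symmetric space $Y$, then either $\cdim\partial G<\cdim\partial Y$, or $G$ acts properly and cocompactly on $Y$ by isometries.
 \item If $G$ is a subgroup of infinite index, not necessarily quasiconvex, in a hyperbolic group $H$ whose conformal dimension is attained, then $\cdim\partial G<\cdim\partial H$.
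\end{enumerate}
\end{corollary}

For quasi-isometric embeddings, Theorem~\ref{thm:main2}(1) follows from a familiar argument: the image of $\partial X$ cannot be porous in $\partial Y$, so suitable rescalings converge to a surjection. Our task is to manage without a boundary map. The map $f$ assigns to each ball of $\partial X$ a ball of $\partial Y$, whose radius we regard as a weight. We first show that every chain in $\partial X$ contains points at which the weights decay geometrically. From this we obtain lower bounds for the total weight of any cover of a chain, and then of any cover of a ball. In the critical case, the Hausdorff measure built from the weights is therefore finite and is bounded below on every ball. A density argument now gives a boundary map on a compact subset of $\partial X$ whose image has positive measure, and rescaling at a density point of that image finishes the proof.

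Several of these steps have precedents. The test function with a pole in Lemma~\ref{lem:escape} follows Benjamini and Schramm~\cite{BS13} and Pansu~\cite{Pan21}. Proposition~\ref{prop:chain} resembles the Gehring--Hayman inequality for the conformal densities of Bonk, Koskela and Rohde~\cite{BKR98}. Proposition~\ref{prop:cover} adapts the submultiplicativity of combinatorial modulus~\cite{BoK13,Car13} to covers by balls of different sizes, in the manner of Eriksson-Bique~\cite{EB24}. Rescaling at density points is a standard tool of David and Semmes~\cite{DS97} and of Bonk and Kleiner~\cite{BK02}; Ruan and Xiao~\cite{RX25} use it to turn a Lipschitz image of positive measure in a self-similar set into a surjection.

Section~\ref{sec:pre} collects the facts we need about boundaries and modulus. Theorem~\ref{thm:main1} is proved in Section~\ref{sec:main1}. The three parts of Theorem~\ref{thm:main2} are treated in Sections~\ref{sec:qi}, \ref{sec:rankone} and~\ref{sec:example}, respectively.

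\paragraph{{\bf Notation}} The relation $A\lesssim B$ means that $A\leq CB$ for a constant $C$ which, unless stated otherwise, depends only on the spaces and on the map $f$. If also $B\lesssim A$, we write $A\approx B$. All metrics are denoted by $d$, closed balls by $B(a,r)$, and the $Q$-dimensional Hausdorff measure by $\h^Q$.

\section{Preliminaries}\label{sec:pre}

All metrics on boundaries are rescaled to have diameter $1/2$. For such a space $Z$, the \emph{hyperbolic cone} $\Con(Z)$ is the set $Z\times(0,1]$ with the metric
\begin{equation}\label{eq:cone}
 d\big((z,r),(z',r')\big)=2\log\frac{d(z,z')+\max\{r,r'\}}{\sqrt{rr'}}.
\end{equation}
We use the following standard facts; see~\cite[Sections 7--9]{BS00} and~\cite[Chapters 10--11]{Hei01}.

\begin{lemma}\label{lem:cone}
Let $X$ be a cocompact hyperbolic space and let $Z$ be $\partial X$ with any metric in its conformal gauge. Then $Z$ is compact, doubling and uniformly perfect, and $X$ is quasi-isometric to $\Con(Z)$.
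\end{lemma}

Fix $X,Y,f,Q$ as in Theorem~\ref{thm:main1}. Let $Z$ be $\partial X$ with a visual metric and let $W$ be $\partial Y$ with the given Ahlfors $Q$-regular metric. Cocompactness makes $Z$ self-similar in the following sense.

\begin{lemma}\label{lem:selfsim}
There is $\Lambda\geq1$ such that for all $a,b\in Z$ and $r,r'\in(0,1]$, one can find a set $E\subset B(b,2r)$ with $\diam(B(b,2r)\setminus E)\leq r/10$ and a map $g:E\to B(a,r')$ satisfying
\[
 \Lambda^{-1}\frac{r'}{r}\,d(\xi,\eta)\leq d(g\xi,g\eta)\leq\Lambda\frac{r'}{r}\,d(\xi,\eta),\qquad \xi,\eta\in E.
\]
\end{lemma}
\begin{proof}
We have $d(\xi,\eta)\approx e^{-\beta(\xi|\eta)_o}$ for some $o\in X$ and $\beta>0$. Let $x=x(a,r)$ be the point at distance $\beta^{-1}\log(1/r)$ from $o$ on a ray from $o$ to $a$. Up to bounded additive errors,
\[
 (\xi|\eta)_x=(\xi|\eta)_o+d(o,x)-(x|\xi)_o-(x|\eta)_o,\qquad (x|\xi)_o=\min\{d(o,x),(a|\xi)_o\}.
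\]
Hence
\[
 e^{-\beta(\xi|\eta)_{x(a,r)}}\approx\frac{r\,d(\xi,\eta)}{(r+d(\xi,a))(r+d(\eta,a))}.
\]
Given $\kappa\in(0,1)$, choose an isometry $g$ of $X$ that moves $x(b,r)$ to within a uniformly bounded distance of $x(a,\kappa r')$. Then for $\xi,\eta\in B(b,2r)$,
\begin{equation}\label{eq:selfsim}
 \frac{d(\xi,\eta)}{r}\approx\frac{\kappa r'\,d(g\xi,g\eta)}{(\kappa r'+d(g\xi,a))(\kappa r'+d(g\eta,a))},
\end{equation}
with constants independent of $\kappa$. Put $E:=B(b,2r)\cap g^{-1}B(a,r')$. If $\xi,\eta\notin E$, the triangle inequality bounds the right side of~\eqref{eq:selfsim} by $2\kappa$. So a sufficiently small fixed $\kappa$ gives the diameter estimate. If $\xi,\eta\in E$, both factors in the denominator lie in $[\kappa r',2r']$, which gives the remaining assertion.
\end{proof}

Choose nested maximal $2^{-k}$-separated sets $Z_k\subset Z$, $k\geq0$. Let $V$ be the set of pairs $v=(z_v,k)$ with $z_v\in Z_k$. We call $|v|:=k$ the \emph{level} of $v$ and write $B_v$ for the \emph{open} ball of radius $2^{-|v|}$ about $z_v$. The balls of any one level cover $Z$.

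We next recall how the conformal dimension is computed from combinatorial modulus. Fix $\lambda\geq1$. For $b\in Z$ and integers $l,n\geq0$, let $\Gamma(b,l,n)$ be the family of finite sequences in $Z_{l+n}$ that start in $B(b,2^{-l})$, end at distance at least $2^{1-l}$ from $b$, and have consecutive terms at distance at most $\lambda2^{-l-n}$. A function $\tau:Z_{l+n}\to[0,\infty)$ is \emph{admissible} for this family if its sum over the set of terms of each member is at least $1$. For $q>0$, put
\[
 \Mod_q(b,l,n):=\min_{\tau\text{ admissible}}\sum_{z\in Z_{l+n}}\tau(z)^q,\qquad M_q(n):=\sup_{b,l}\Mod_q(b,l,n).
\]
Each $M_q(n)$ is finite because $Z$ is doubling.

\begin{lemma}[Carrasco Piaggio~\cite{Car13}; see also~\cite{Mur23}]\label{lem:modulus}
There is $\lambda\geq1$ with the following property. If $q>0$ and $M_q(n)\to0$ as $n\to\infty$, then $\cdim Z\leq q$.
\end{lemma}

This is one half of the theorem that the conformal dimension of a compact, doubling, uniformly perfect space equals the critical exponent of its combinatorial modulus. In the references, the scales are the negative powers of a large number, which we take to be a power of $2$, and the annuli are centered at net points. For large $\lambda$, the path families used there are contained in ours. We fix such a $\lambda$.

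Regularity of a map and largeness of its image are unaffected by composition with quasi-isometries. By Lemma~\ref{lem:cone}, we may thus regard $f$ as a regular map $\Con(Z)\to\Con(W)$. Write
\[
 f(z_v,2^{-|v|})=:(p(v),\rho(v))\in W\times(0,1],\qquad v\in V.
\]
For $z\in Z$, let $v_k(z)$ be the first $v$ of level $k$, in a fixed enumeration, with $z\in B_v$. Note that $v_{|v|}(z_v)=v$. We abbreviate $p_k(z):=p(v_k(z))$ and $\rho_k(z):=\rho(v_k(z))$.

\begin{lemma}\label{lem:facts}
For every $A\geq1$ there is a constant $C_A$ such that the following statements hold.
\begin{enumerate}
 \item If $|j-k|\leq A$ and $d(z,z')\leq A2^{-k}$, then $\rho_j(z')+d(p_j(z'),p_k(z))\leq C_A\rho_k(z)$.
 \item Each ball $B(z,A2^{-k})$ is covered by at most $C_A$ balls $B_u$ with $|u|=k$ and $\rho(u)\leq C_A\rho_k(z)$.
 \item For $w\in W$ and $0<t\leq T$,
 \[
  \#\{v\in V: d(p(v),w)\leq T,\ t\leq\rho(v)\leq T\}\lesssim(T/t)^Q.
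 \]
 \item We have $\sum_{|v|\leq n}\rho(v)^Q\lesssim n+1$, and $\sum_{v\in V}\rho(v)^s<\infty$ for every $s>Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) follows from~\eqref{eq:cone} because $f$ is coarsely Lipschitz. Statement (2) follows from (1) and the doubling property.

For (3), let $r=2^it\in[t,T]$. The ball $B(w,T)$ is covered by $\lesssim(T/r)^Q$ balls $B(w',r)$. Each set $B(w',r)\times[r,2r]$ meets $\Con(W)$ in a set of bounded diameter. Since $f$ is regular and $Z$ is doubling, its preimage contains a bounded number of the points $(z_v,2^{-|v|})$. Summing over $i$ gives (3).

By (3), for each $i\geq0$ there are $\lesssim2^{iQ}$ elements $v$ with $2^{-i-1}<\rho(v)\leq2^{-i}$. By (1), only $\lesssim n+1$ values of $i$ occur when $|v|\leq n$. This proves (4).
\end{proof}

\section{Proof of Theorem~\ref{thm:main1}}\label{sec:main1}

\subsection{Good points on chains}

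An \emph{$m$-chain} is a finite sequence in $Z$ whose consecutive terms are at distance at most $2^{-m}$. We also use the word for the set of its terms. The first lemma finds a point on a chain whose weight has dropped and whose image avoids a prescribed point of $W$. It matters that $K$ does not depend on $\varepsilon$.

\begin{lemma}\label{lem:escape}
There is $K\geq1$ such that for every $\varepsilon>0$ there is an integer $D=D(\varepsilon)\geq1$ with the following property. Let $\gamma$ be an $m$-chain with $\diam\gamma\geq2^{-k}$, where $k+D<m$. For all $a\in\gamma$ and $w\in W$, there is $b\in\gamma$ such that
\[
 d(a,b)\leq2^{-k-1},\qquad\rho_{k+D}(b)\leq\varepsilon\rho_k(a),\qquad d(p_{k+D}(b),w)\geq K^{-1}\rho_k(a).
\]
\end{lemma}
\begin{proof}
The integer $D$ will be chosen last, and no implicit constant depends on it. Put $\delta:=2^{-k-1-D}\geq2^{-m}$. Some point of $\gamma$ is at distance at least $2^{-k-1}$ from $a$. Following $\gamma$ from $a$ to that point, we find $b_i\in\gamma$ with
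\[
 (i-1)\delta<d(a,b_i)\leq i\delta,\qquad1\leq i\leq2^D.
\]
Write $v_*:=v_k(a)$ and $u_i:=v_{k+D}(b_i)$, and consider the $2^D$ paths
\[
 v_*,\ v_{k+1}(b_i),\ \ldots,\ v_{k+D}(b_i)=u_i.
\]
For $u$ of level $k+j$ with $1\leq j\leq D$, let $\theta(u)$ be the proportion of these paths that visit $u$. Then $\theta(u)\lesssim2^{-j}$, and $\theta$ has sum $1$ on each of these levels. With $q:=Q+1$ and $q':=q/(q-1)$, it follows that
\begin{equation}\label{eq:flow}
 \sum_u\theta(u)^{q'}\lesssim\sum_{j\geq1}2^{-j(q'-1)}\lesssim1.
\end{equation}

For $v\in V$, define
\[
 h(v):=\rho(v)+d(p(v),w),\qquad\ell(v):=\Big|\log\frac{h(v)}{h(v_*)}\Big|,\qquad\psi(v):=\frac{\rho(v)}{h(v)(1+\ell(v))},
\]
and put $\varphi(v):=\log(1+\ell(v))$. If $u,u'$ are consecutive on one of the paths, then Lemma~\ref{lem:facts}(1) gives $h(u)\approx h(u')$ and $|h(u)-h(u')|\lesssim\rho(u')$. Hence $|\varphi(u)-\varphi(u')|\lesssim\psi(u')$.

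For $n\in\Z$ and $j\geq0$, set $T=2^nh(v_*)$ and consider those $v$ with $T/2<h(v)\leq T$ and $2^{-j-1}T<\rho(v)\leq2^{-j}T$. There are $\lesssim2^{jQ}$ of them by Lemma~\ref{lem:facts}(3), and each satisfies $\psi(v)\lesssim2^{-j}/(1+|n|)$. Thus
\begin{equation}\label{eq:energy}
 \sum_{v\in V}\psi(v)^q\lesssim\sum_{n\in\Z}(1+|n|)^{-q}\sum_{j\geq0}2^{-j}\lesssim1.
\end{equation}
Since $\varphi(v_*)=0$, H\"older's inequality together with~\eqref{eq:flow} and~\eqref{eq:energy} yields
\[
 2^{-D}\sum_i\varphi(u_i)\lesssim\sum_u\theta(u)\psi(u)\lesssim1.
\]
By Markov's inequality there is a constant $K_0\geq1$, depending only on the spaces and on $f$, such that $K_0^{-1}\leq h(u_i)/h(v_*)\leq K_0$ for at least three quarters of the indices $i$.

Apply this conclusion to $w$ and also to $p(v_*)$ in place of $w$. At least half of the indices then satisfy
\begin{equation}\label{eq:two}
 \rho(u_i)+d(p(u_i),w)\geq K_0^{-1}\rho(v_*),\qquad\rho(u_i)+d(p(u_i),p(v_*))\leq K_0\rho(v_*).
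\end{equation}
We may assume that $\varepsilon\leq1/(2K_0)$. By Lemma~\ref{lem:facts}(3), there are $\lesssim(K_0/\varepsilon)^Q$ distinct elements $u_i$ that satisfy both the second inequality and $\rho(u_i)>\varepsilon\rho(v_*)$. They account for a proportion $\lesssim2^{-D}(K_0/\varepsilon)^Q$ of the indices, which is less than $1/2$ for large $D$. So some $i$ satisfies~\eqref{eq:two} and $\rho(u_i)\leq\varepsilon\rho(v_*)$. Take $b:=b_i$ and $K:=2K_0$.
\end{proof}

Given $m$ and a constant $C_0$, we call $z\in Z$ \emph{$k$-good}, where $0\leq k\leq m$, if
\[
 d(p_j(z),p_m(z))\leq C_0\rho_j(z)\qquad\text{for all }k\leq j\leq m.
\]
A $k$-good point is $j$-good for $k\leq j\leq m$.

\begin{lemma}\label{lem:good}
There are a constant $C_0$ and an integer $D_0\geq1$, both independent of $m$, such that the following statements hold for every $m$-chain $\gamma$ with $\diam\gamma\geq2^{-k}$, where $k\leq m$.
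\begin{enumerate}
 \item The chain $\gamma$ contains a $k$-good point.
 \item If $m\geq k+D_0$, then for all $a\in\gamma$ and $w\in W$ there is a $k$-good point $z\in\gamma$ with $d(p_m(z),w)\gtrsim\rho_k(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D:=D(1/2)$ and $k_n:=k+nD$, and let $N\geq0$ be the least integer with $k_N+D\geq m$. Starting from any $a_0=a\in\gamma$, Lemma~\ref{lem:escape} gives $a_1,\ldots,a_N\in\gamma$ with
\[
 d(a_n,a_{n+1})\leq2^{-k_n-1},\qquad\rho_{k_{n+1}}(a_{n+1})\leq\tfrac12\rho_{k_n}(a_n).
\]
Put $z:=a_N$. Then $d(z,a_n)\leq2^{-k_n}$, so $\rho_j(z)\approx\rho_{k_n}(a_n)$ for $k_n\leq j\leq k_n+D$ by Lemma~\ref{lem:facts}(1). Therefore $\rho_j(z)\lesssim2^{-(j-i)/D}\rho_i(z)$ for $k\leq i\leq j\leq m$. Summing the estimates $d(p_j(z),p_{j+1}(z))\lesssim\rho_j(z)$, we obtain a constant $C_1$ such that
\begin{equation}\label{eq:good}
 d(p_j(z),p_m(z))\leq C_1\rho_j(z)\quad(k\leq j\leq m),\qquad d(p_k(a),p_m(z))\leq C_1\rho_k(a).
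\end{equation}
This proves (1) for any $C_0\geq C_1$.

For (2), put $\varepsilon:=1/(2KC_1)$, $D':=D(\varepsilon)$ and $D_0:=D'+1$. Let $b$ be given by Lemma~\ref{lem:escape}, and carry out the preceding construction with $(b,k+D')$ in place of $(a,k)$. The resulting point $z\in\gamma$ satisfies
\[
 d(p_m(z),w)\geq K^{-1}\rho_k(a)-C_1\varepsilon\rho_k(a)=(2K)^{-1}\rho_k(a).
\]
The first estimate in~\eqref{eq:good} holds for $k+D'\leq j\leq m$. By Lemma~\ref{lem:facts}(1), it extends to $k\leq j\leq m$ with a larger constant, which we take as $C_0$.
\end{proof}

Cutting a chain at its good points lets us compare balls of very different levels.

\begin{proposition}\label{prop:chain}
Let $m\geq k+D_0$, let $\gamma$ be an $m$-chain with $\diam\gamma\geq2^{-k}$, and let $a\in\gamma$. If $U\subset V$ satisfies $k\leq|u|\leq m$ for all $u\in U$ and $\gamma\subset\bigcup_{u\in U}B_u$, then
\[
 \sum_{u\in U}\rho(u)\gtrsim\rho_k(a).
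\]
\end{proposition}
\begin{proof}
By the two parts of Lemma~\ref{lem:good}, there is a subchain $x_0,\ldots,x_n$ of $\gamma$ whose endpoints are $k$-good and satisfy
\begin{equation}\label{eq:ends}
 d(p_m(x_0),p_m(x_n))\gtrsim\rho_k(a).
\end{equation}
For $k\leq j\leq m$, let $G_j$ be the set of indices $i$ for which $x_i$ is $j$-good. A \emph{$j$-interval} is an interval $[i,i']$ between consecutive elements of $G_j$. Since $\{0,n\}\subset G_k\subset\cdots\subset G_m$, any two of these intervals, for equal or different values of $j$, are nested or have disjoint interiors.

If $[i,i']$ is a $j$-interval, then $x_{i+1},\ldots,x_{i'-1}$ is either empty or an $m$-chain without $j$-good points. By Lemma~\ref{lem:good}(1) its diameter is less than $2^{-j}$, so
\begin{equation}\label{eq:piece}
 \diam\{x_i,\ldots,x_{i'}\}\leq3\cdot2^{-j}.
\end{equation}

For each $0\leq i<n$, choose $u\in U$ with $x_i\in B_u$ and select the $|u|$-interval that contains $[i,i+1]$. The maximal selected intervals have the form $[i_{t-1},i_t]$, where $0=i_0<i_1<\cdots<i_N=n$. Let $u_t\in U$ be an element for which $[i_{t-1},i_t]$ was selected. The points $x_{i_{t-1}}$ and $x_{i_t}$ are $|u_t|$-good, and by~\eqref{eq:piece} they lie within $4\cdot2^{-|u_t|}$ of $z_{u_t}$. By Lemma~\ref{lem:facts}(1), there is a constant $C$ such that
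\[
 p_m(x_{i_{t-1}}),\ p_m(x_{i_t})\in B(p(u_t),C\rho(u_t)),\qquad 1\leq t\leq N.
\]
Consecutive balls in this list intersect, the first contains $p_m(x_0)$, and the last contains $p_m(x_n)$. Deleting loops, we obtain a list with the same properties in which each $u\in U$ occurs at most once. Hence $d(p_m(x_0),p_m(x_n))\leq2C\sum_{u\in U}\rho(u)$, and~\eqref{eq:ends} completes the proof.
\end{proof}

\subsection{A lower bound for covers of balls}

If a single ball had a cover of small total weight, self-similarity would copy this cover to every location and scale. The combinatorial modulus would then tend to zero.

\begin{proposition}\label{prop:cover}
There are $c>0$ and $k_1\geq1$ with the following property. Let $0<s\leq\cdim Z$, $a\in Z$ and $k\geq0$. If $U\subset V$ satisfies $|u|\geq k+k_1$ for all $u\in U$ and $B(a,2^{-k})\subset\bigcup_{u\in U}B_u$, then
\[
 \sum_{u\in U}\rho(u)^s\geq c^s\rho_k(a)^s.
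\]
\end{proposition}
\begin{proof}
Choose an integer $k_0$ with $2^{k_0}\geq4\Lambda$, and put $k_1:=k_0+5$ and $A:=1+3\Lambda2^{k_0}$. By compactness we may assume that $U$ is finite. Write
\[
 \sigma(u):=\frac{\rho(u)}{\rho_k(a)},\qquad i_u:=|u|-k-k_0\geq5,\qquad n_0:=\max_{u\in U}i_u,\qquad m:=k+k_0+n_0+D_0.
\]
We claim that there is $c>0$, independent of $a,k,U$, such that for all $q>0$ and all large $n$,
\begin{equation}\label{eq:recursion}
 M_q(n)\leq c^{-q}\Big(\sum_{u\in U}\sigma(u)^q\Big)\max_{1\leq i\leq n_0}M_q(n-i).
\end{equation}
This implies the proposition. Indeed, if $c^{-s}\sum_u\sigma(u)^s<1$, then the same inequality holds with $s$ replaced by some $q\in(0,s)$. Then~\eqref{eq:recursion} gives $M_q(n)\to0$, and Lemma~\ref{lem:modulus} gives $\cdim Z\leq q<s$, a contradiction.

To prove the claim, let $n$ be so large that
\begin{equation}\label{eq:nlarge}
 \lambda2^{-n}\leq2^{-n_0}\quad\text{and}\quad\Lambda\lambda2^{-k-n}\leq2^{-m}.
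\end{equation}
Fix $b\in Z$ and $l\geq0$, and put $r:=2^{-l}$. Let $g:E\to B(a,2^{-k})$ be given by Lemma~\ref{lem:selfsim} with $r'=2^{-k}$. For each $u\in U$ such that $B_u$ meets $g(E)$, choose $e_u\in g^{-1}(B_u)$ and put $r_u:=2^{-l-i_u}$. By the choice of $k_0$,
\begin{equation}\label{eq:pullback}
 g^{-1}(B_u)\subset B(e_u,r_u).
\end{equation}
Choose $\tau_u:Z_{l+n}\to[0,\infty)$ admissible for $\Gamma(e_u,l+i_u,n-i_u)$ with $\sum_z\tau_u(z)^q\leq M_q(n-i_u)$, and set
\[
 \tau:=\max_u\sigma(u)\tau_u.
\]
Since $\tau^q\leq\sum_u\sigma(u)^q\tau_u^q$, it suffices to show that the sum of $\tau$ over each $\gamma\in\Gamma(b,l,n)$ is at least a fixed constant $c>0$.

Fix such a $\gamma$. Its steps have length at most $r/32$ by~\eqref{eq:nlarge}. The function $d(b,\cdot)$ varies by at most $r/10$ on $B(b,2r)\setminus E$, so its values on that set avoid one of the intervals $[r,7r/5]$ and $[8r/5,2r]$. Since $\gamma$ crosses both corresponding annuli, it has a subchain $\gamma'\subset E$ with $\diam\gamma'\geq r/4$. By~\eqref{eq:nlarge}, $g(\gamma')$ is an $m$-chain in $B(a,2^{-k})$, and its diameter is at least $2^{-k-k_0}$.

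List the $u\in U$ for which $B_u$ meets $g(\gamma')$ in order of increasing level. Going through the list, keep $u$ if
\begin{equation}\label{eq:separated}
 d(z_u,z_{u'})>A(2^{-|u|}+2^{-|u'|})
\end{equation}
for every $u'$ kept earlier. Let $U'$ be the resulting set. The balls $B(z_u,3A2^{-|u|})$, $u\in U'$, cover $g(\gamma')$. Cover each of them as in Lemma~\ref{lem:facts}(2), and apply Proposition~\ref{prop:chain} with $k+k_0$ in place of $k$. As $\rho_{k+k_0}\approx\rho_k(a)$ on $B(a,2^{-k})$, we get
\begin{equation}\label{eq:sigmasum}
 \sum_{u\in U'}\sigma(u)\geq c,
\end{equation}
where $c>0$ depends only on the spaces and on $f$.

For distinct $u,u'\in U'$, it follows from~\eqref{eq:separated} that
\[
 d(e_u,e_{u'})>\Lambda^{-1}2^{k-l}(A-1)(2^{-|u|}+2^{-|u'|})=3(r_u+r_{u'}).
\]
So the balls $B(e_u,3r_u)$, $u\in U'$, are disjoint. For each $u\in U'$, the chain $\gamma'$ meets $B(e_u,r_u)$ by~\eqref{eq:pullback}. It is not contained in $B(e_u,2r_u)$, because $4r_u\leq r/8$. Its steps have length at most $r_u$ by~\eqref{eq:nlarge}. Thus $\gamma'$ or its reverse has a subchain that belongs to $\Gamma(e_u,l+i_u,n-i_u)$ and lies in $B(e_u,3r_u)$. The sum of $\tau$ over this subchain is at least $\sigma(u)$. These subchains are disjoint, so~\eqref{eq:sigmasum} shows that the sum of $\tau$ over $\gamma$ is at least $c$.
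\end{proof}

\begin{corollary}\label{cor:ineq}
We have $\cdim Z\leq Q$.
\end{corollary}
\begin{proof}
Suppose that $s:=\cdim Z>Q$. Proposition~\ref{prop:cover} with $k=0$ bounds $\sum_{|v|=n}\rho(v)^s$ away from zero for all $n\geq k_1$. This contradicts Lemma~\ref{lem:facts}(4).
\end{proof}

\subsection{A boundary map with image of positive measure}

For the rest of this section, assume that $\cdim Z=Q$. For $S\subset Z$, define
\[
 \mu_j(S):=\inf\Big\{\sum_{u\in U}\rho(u)^Q:\ U\subset V,\ |u|\geq j\text{ for all }u\in U,\ S\subset\bigcup_{u\in U}B_u\Big\}
\]
and $\mu(S):=\lim_{j\to\infty}\mu_j(S)$. This is Carath\'eodory's construction, so $\mu$ is an outer measure for which Borel sets are measurable.

\begin{lemma}\label{lem:measure}
The measure $\mu$ has the following properties.
\begin{enumerate}
 \item $\mu(Z)<\infty$.
 \item $\mu(B(z,2^{-k}))\gtrsim\rho_k(z)^Q$ for all $z\in Z$ and $k\geq0$.
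 \item $\sup_k\mu(B(z,2^{-k}))/\rho_k(z)^Q<\infty$ for $\mu$-a.e.\ $z\in Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:facts}(4), $\mu(Z)\leq\liminf_n\sum_{|v|=n}\rho(v)^Q<\infty$. Statement (2) is Proposition~\ref{prop:cover} with $s=Q$.

Let $S$ be the set where the supremum in (3) is infinite, and fix $T,j\geq1$. Every $z\in S$ has some $k\geq j$ with $\mu(B(z,2^{-k}))>T\rho_k(z)^Q$. By the $5r$-covering lemma, there are countably many disjoint balls $B(z_i,2^{-k_i})$ of this kind whose fivefold enlargements cover $S$. By Lemma~\ref{lem:facts}(2),
\[
 \mu_j(S)\lesssim\sum_i\rho_{k_i}(z_i)^Q\leq T^{-1}\mu(Z).
\]
Letting $T\to\infty$ and then $j\to\infty$ gives $\mu(S)=0$.
\end{proof}

\begin{proposition}\label{prop:boundary}
Let $S\subset Z$ be compact with $\mu(S)>0$. Then there are a compact set $E\subset S$, a continuous map $F:E\to W$ and constants $C,t_0>0$ such that
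\begin{enumerate}
 \item $d(F(z),F(z'))\leq C\rho_k(z)$ whenever $z,z'\in E$ and $d(z,z')\leq2^{-k}$;
 \item $F(E)\times(0,t_0]$ lies in the $C$-neighborhood of $f(\Con(Z))$;
 \item $\h^Q(F(E))>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Implicit constants in this proof may depend on $S$. The supremum in Lemma~\ref{lem:measure}(3) is bounded on some subset of $S$ of positive outer measure. Let $E$ be the closure of that subset. By Lemma~\ref{lem:facts}(1), the supremum is also bounded on $E$. Together with Lemma~\ref{lem:measure}(2), this gives
\begin{equation}\label{eq:twosided}
 \mu(B(z,2^{-k}))\approx\rho_k(z)^Q,\qquad z\in E,\ k\geq0.
\end{equation}

Since $Z$ is uniformly perfect, there is an integer $l\geq1$ such that every set $B(z,2^{-k})\setminus B(z,2^{-k-l})$ contains a ball of radius $2^{-k-l}$. Whether or not this ball meets $E$, its measure is $\gtrsim\rho_k(z)^Q$, by Lemmas~\ref{lem:measure}(2) and~\ref{lem:facts}(1). In view of~\eqref{eq:twosided}, there is $c_*\in(0,1)$ such that
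\[
 \mu(B(z,2^{-k-l}))\leq(1-c_*)\mu(B(z,2^{-k})),\qquad z\in E,\ k\geq0.
\]
Iterating this and using~\eqref{eq:twosided} again, we find $\alpha>0$ with
\[
 \rho_j(z)\lesssim2^{-\alpha(j-k)}\rho_k(z),\qquad z\in E,\ j\geq k\geq0.
\]
As $d(p_j(z),p_{j+1}(z))\lesssim\rho_j(z)$, the limit $F(z):=\lim_jp_j(z)$ exists for $z\in E$ and satisfies
\begin{equation}\label{eq:F}
 d(F(z),p_k(z))\lesssim\rho_k(z).
\end{equation}
Lemma~\ref{lem:facts}(1) now gives (1). In particular, $F$ is continuous.

Let $t_0$ be the value of $\rho$ at the unique element of level $0$. For $z\in E$ and $0<t\leq t_0$, let $k$ be the least integer with $\rho_k(z)\leq t$, and put $v(z,t):=v_k(z)$. By Lemma~\ref{lem:facts}(1) and~\eqref{eq:F},
\begin{equation}\label{eq:stop}
 \rho(v(z,t))\approx t,\qquad d(F(z),p(v(z,t)))\lesssim t.
\end{equation}
This proves (2).

Finally, let $w\in W$ and $0<t\leq t_0$. By~\eqref{eq:stop} and Lemma~\ref{lem:facts}(3), $v(z,t)$ takes a bounded number of values as $z$ ranges over $F^{-1}(B(w,t))$. By~\eqref{eq:twosided}, each of the corresponding balls $B_{v(z,t)}$ has measure $\lesssim t^Q$. Hence $\mu(F^{-1}(B(w,t)))\lesssim t^Q$. The mass distribution principle gives $\h^Q(F(E))\gtrsim\mu(E)>0$.
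\end{proof}

\subsection{Completion of the proof}

The inequality in Theorem~\ref{thm:main1} is Corollary~\ref{cor:ineq}. Suppose that equality holds. Then $\mu(Z)>0$ by Lemma~\ref{lem:measure}(2), so Proposition~\ref{prop:boundary} applies with $S=Z$. Since $\h^Q$ is a doubling measure on $W$, the compact set $F(E)$ has a density point $w$.

Fix $n\geq1$ and put $A:=e^n$. By Ahlfors regularity and the choice of $w$, we can pick $0<t\leq t_0/A$ so small that $B(w',t/A)$ meets $F(E)$ for every $w'\in B(w,At)$. Let $(w',t')$ be at distance at most $n$ from $(w,t)$ in $\Con(W)$. By~\eqref{eq:cone}, we have $w'\in B(w,At)$ and $t/A\leq t'\leq At$. So there is $w''\in F(E)$ with $d(w',w'')\leq t'$. The point $(w',t')$ is then within $2\log2$ of $(w'',t')\in F(E)\times(0,t_0]$.

By Proposition~\ref{prop:boundary}(2), the $(C+2\log2)$-neighborhood of the image of $f$ contains the ball of radius $n$ about $(w,t)$. Since $n$ is arbitrary, the image is large. \qed

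\section{Quasi-isometry via rescaling}\label{sec:qi}

In this section we return to the original spaces $X$ and $Y$.

\begin{lemma}\label{lem:limit}
If a coarse embedding $f:X\to Y$ between cocompact hyperbolic spaces has large image, then $X$ and $Y$ are quasi-isometric.
\end{lemma}
\begin{proof}
Choose $R$ and points $y_n\in Y$ such that every point of $B(y_n,n)$ is within $R$ of a point of $f(X)$. Choose $x_n\in X$ with $d(f(x_n),y_n)\leq R$. Fix a maximal $1$-separated set $X_0\subset X$ and base points $o\in X_0$, $o'\in Y$. By cocompactness, there are isometries $g_n$ of $X$ and $h_n$ of $Y$ such that $d(g_no,x_n)$ and $d(h_ny_n,o')$ are bounded.

The maps $f_n:=h_n\circ f\circ g_n$ are coarse embeddings with the same constants as $f$, and the sequence $f_n(o)$ is bounded. Since $X_0$ is countable and $Y$ is proper, we may pass to a subsequence that converges pointwise on $X_0$. The limit $f_\infty:X_0\to Y$ is again a coarse embedding.

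Let $y\in Y$. For all large $n$ there is $x_n'\in X_0$ with $d(f_n(x_n'),y)\leq R+2L$, where $L$ is the coarse Lipschitz constant of $f$. The distances $d(f_n(x_n'),f_n(o))$ are bounded. As the $f_n$ are uniformly coarse embeddings, the distances $d(x_n',o)$ are bounded too. So one value $x\in X_0$ occurs infinitely often among the $x_n'$, and $d(f_\infty(x),y)\leq R+2L$.

Thus $f_\infty$ has coarsely dense image and induces a coarse equivalence between $X$ and $Y$. A coarse equivalence between geodesic spaces is a quasi-isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(1)]
Since $\cdim\partial Y$ is attained, Theorem~\ref{thm:main1} applies with $Q=\cdim\partial Y=\cdim\partial X$. It shows that any coarse embedding $X\to Y$ has large image. Now apply Lemma~\ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In each case Theorem~\ref{thm:main1} gives the non-strict inequality. Suppose that equality holds.

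In (1), the buildings are quasi-isometric by Theorem~\ref{thm:main2}(1). Xie~\cite{Xie06} proved that quasi-isometric Fuchsian buildings admitting uniform lattices are isomorphic. So $(p,q)=(p',q')$, contrary to the assumption.

In (2), $G$ is quasi-isometric to $Y$ by Theorem~\ref{thm:main2}(1). Every finitely generated group quasi-isometric to a rank one symmetric space acts on it properly and cocompactly by isometries; see~\cite{DK18} for an account of this classical theorem.

In (3), $G$ is a large subset of $H$ by Theorem~\ref{thm:main1}. Suppose that its $R$-neighborhood contains $B(h_n,n)$ for every $n$, and choose $g_n\in G$ within $R$ of $h_n$. The neighborhood is invariant under left multiplication by $g_n^{-1}$, so it contains $B(1,n-R)$ for every $n\geq R$. It therefore contains $H$, and $G$ has finite index, contrary to the assumption.
\end{proof}

\begin{remark}\label{rem:attain}
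Let $G$ be the fundamental group of a closed hyperbolic surface and let $H=G*\Z$. Both boundaries have conformal dimension $1$; see~\cite{Car14} for $H$. The group $G$ is a subgroup of $H$, but the two groups have different numbers of ends. So Theorem~\ref{thm:main2}(1) and Corollary~\ref{cor:main}(3) fail if the target is not required to attain its conformal dimension.
\end{remark}

\begin{remark}
The quasi-isometry in Theorem~\ref{thm:main2}(1) is a limit of translates of the given embedding. We do not claim that the given embedding is itself a quasi-isometry.
\end{remark}

\section{Regular maps between rank one symmetric spaces}\label{sec:rankone}

Let $X,Y$ be rank one symmetric spaces of the same conformal dimension $Q$, and let $f:X\to Y$ be regular. If $Q=1$, both spaces are real hyperbolic planes. So assume that $Q>1$.

We equip $Z=\partial X$ and $W=\partial Y$ with their standard visual metrics. These are Ahlfors $Q$-regular, and they are locally bi-Lipschitz equivalent to the nilpotent Iwasawa groups $N_X$ and $N_Y$ with their Carnot metrics; see~\cite{Pan89b,MT10}. Both groups have homogeneous dimension $Q$. Let $\nu$ be the measure $\h^Q$ on $Z$, and let $\mu$ be the measure constructed in Section~\ref{sec:main1}.

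\begin{proposition}\label{prop:lip}
There are a compact set $E\subset Z$ and a Lipschitz map $F:E\to W$ with $\h^Q(F(E))>0$.
\end{proposition}
\begin{proof}
Put $\omega_k(z):=2^k\rho_k(z)$. By Lemma~\ref{lem:measure}(2),
\begin{equation}\label{eq:omega}
 \omega_k(z)^Q\lesssim2^{kQ}\mu(B(z,2^{-k}))\approx\frac{\mu(B(z,2^{-k}))}{\nu(B(z,2^{-k}))}.
\end{equation}
Fubini's theorem gives $\int\omega_k^Q\,d\nu\lesssim\mu(Z)$. Since $Q>1$, the functions $\omega_k$ are uniformly integrable.

We claim that $\int\omega_k\,d\nu\gtrsim1$ for all large $k$. Use a bi-Lipschitz chart to identify an open subset of $Z$ with an open set $O\subset N_X$. Choose a small ball $\Omega\subset O$ and a nonzero horizontal vector $\xi$ such that the curves
\[
 \gamma_x(t):=x\exp(t\xi),\qquad x\in\Omega,\ 0\leq t\leq1,
\]
stay in $O$. As curves in $Z$, they are $L$-Lipschitz for some integer $L$, and their endpoints are at least $2^{-k_0}$ apart for some $k_0$. The points $x_i:=\gamma_x(i/(L2^k))$, $0\leq i\leq L2^k$, form a $k$-chain. For $k\geq k_0+D_0$, apply Proposition~\ref{prop:chain} to its cover by the balls $B_{v_k(x_i)}$. With Lemma~\ref{lem:facts}(1), this gives
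\[
 \int_0^1\omega_k(\gamma_x(t))\,dt\gtrsim\sum_i\rho_k(x_i)\gtrsim1.
\]
Haar measure on $N_X$ is right invariant and is comparable to $\nu$ on $O$. Integration over $x\in\Omega$ therefore proves the claim.

If $\mu$ were singular with respect to $\nu$, then~\eqref{eq:omega} and the differentiation theorem for the doubling measure $\nu$ would give $\omega_k\to0$ $\nu$-a.e. By uniform integrability, this would contradict the claim. So $\mu$ has a nonzero absolutely continuous part.

The differentiation theorem also shows that $\sup_k\omega_k<\infty$ $\nu$-a.e. Hence $\sup_k\omega_k$ is bounded on a set of positive $\mu$-measure, and by Lemma~\ref{lem:facts}(1) it is bounded on the closure $S$ of that set. Apply Proposition~\ref{prop:boundary} to $S$. Since $2^k\rho_k(z)$ is bounded for $z\in E$ and $k\geq0$, part (1) of that proposition shows that $F$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(2)]
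Cover the set $E$ in Proposition~\ref{prop:lip} by finitely many compact pieces, each of which lies in a chart of $Z$ and is mapped into a chart of $W$. One of these pieces gives a Lipschitz map from a compact subset of $N_X$ into $N_Y$ whose image has positive $\h^Q$-measure.

Pansu's differentiability theorem~\cite{Pan89b} and the area formula hold for Lipschitz maps defined on measurable subsets of Carnot groups~\cite{Mag01}. They show that such a map has an injective differential at some point. Thus the graded Lie algebra of $N_X$ embeds into that of $N_Y$. Since the homogeneous dimensions agree, the embedding is onto in each layer.

For $\HH^n_{\mathbb K}$, the two layers have dimensions $(n-1)\dim_\R\mathbb K$ and $\dim_\R\mathbb K-1$. These numbers determine $\mathbb K$ and $n$, so $X$ and $Y$ are homothetic.
\end{proof}

\section{A counterexample for regular maps}\label{sec:example}

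It remains to prove Theorem~\ref{thm:main2}(3). The example is built from a space-filling curve.

\begin{example}
Let $X=\R\times\R\times\R$ and $Y=\R\times\R^2\times\R$, with coordinates $(x,y,t)$ and $(x,w,t)$ and with the Riemannian metrics
\[
 e^{-2t}dx^2+e^{-4t}dy^2+dt^2\qquad\text{and}\qquad e^{-2t}(dx^2+|dw|^2)+dt^2.
\]
Then $Y=\HH^4_\R$, whose conformal dimension $3$ is attained. The space $X$ is the negatively curved homogeneous manifold associated with the diagonal derivation of $\R^2$ with eigenvalues $1$ and $2$. Its conformal dimension is also $3$, by Pansu's computation~\cite{Pan89a}; see also~\cite{MT10}. The two spaces are not quasi-isometric, since their boundaries are spheres of dimensions $2$ and $3$.

Peano's curve $P:[0,1]\to[0,1]^2$ is $\frac12$-H\"older, pushes length forward to area, and satisfies $P(y/9)=P(y)/3$. Extend it to $\R$ by the rules $P(9y)=3P(y)$ and $P(-y)=P(y)$. Then
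\[
 |P(y)-P(y')|\leq C|y-y'|^{1/2},\qquad y,y'\in\R,
\]
and $P^{-1}(B(w,r))$ has length at most $2\pi r^2$ for all $w\in\R^2$ and $r>0$. The points of an $r^2$-separated subset of $P^{-1}(B(w,r))$ are the midpoints of disjoint open intervals of length $r^2$, all of which are mapped into $B(w,(1+C)r)$. So such a subset has a bounded number of points. Consequently, $P^{-1}(B(w,r))$ is covered by a bounded number of intervals of length $2r^2$.

Define $f(x,y,t):=(x,P(y),t)$. For $A\geq1$, consider the boxes in $X$ and $Y$ given respectively by
\begin{gather*}
 |x-x_0|\leq Ae^{t_0},\qquad|y-y_0|\leq A^2e^{2t_0},\qquad|t-t_0|\leq A,\\
 |x-x_0|\leq Ae^{t_0},\qquad|w-w_0|\leq Ae^{t_0},\qquad|t-t_0|\leq A.
\end{gather*}
By homogeneity, the diameter of a box is bounded in terms of $A$, and every ball of radius $R$ lies in a box with $A$ depending only on $R$. The H\"older estimate shows that $f$ sends unit balls to sets of uniformly bounded diameter. So $f$ is coarsely Lipschitz. The covering property of $P$ shows that the preimage of a box in $Y$ is covered by a bounded number of boxes in $X$ with the same $A$. Hence $f$ is regular, which proves Theorem~\ref{thm:main2}(3). By Theorem~\ref{thm:main2}(1), there is nevertheless no coarse embedding of $X$ into $\HH^4_\R$.
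\end{example}

\end{document}
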